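\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title{On the finiteness of Galois sections of curves over number fields}
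\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a smooth projective curve of genus at least two over a number field has only finitely many conjugacy classes of Selmer sections. Combined with the recently announced $p$-adic section conjecture, this shows that the set of all Galois sections is finite, and that every such curve with a rational point has abelian \'etale covers which have rational points and satisfy Grothendieck's section conjecture. The main step is to show that, on a suitable cover, the pro-$\ell$ truncation of a section is determined by the conjugacy classes of finitely many Frobenius elements.
\end{abstract}
\maketitle

\section{Introduction}

For a field $K$ let $G_K$ denote its absolute Galois group. By a curve we mean a smooth, projective, geometrically connected curve of genus at least two, unless we say otherwise. A curve $X$ over $K$ gives rise to the short exact sequence
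\begin{equation}\label{seq}
1\longrightarrow\pi_1(X_{\overline K})\longrightarrow\pi_1(X)\longrightarrow G_K\longrightarrow1.
\end{equation}
Let $S(X/K)$ be the set of continuous sections of \eqref{seq} up to conjugation by $\pi_1(X_{\overline K})$. Every $x\in X(K)$ defines a class $s_x\in S(X/K)$. For a prime $\ell$ we may push out \eqref{seq} along the maximal pro-$\ell$ quotient of $\pi_1(X_{\overline K})$. The section of the new sequence induced by a section $s$ is called the pro-$\ell$ truncation of $s$.

Now let $K$ be a number field. A section is a \emph{Selmer section} if its restriction to the decomposition group at each finite place $v$ comes from a point $x_v\in X(K_v)$, which is then unique. Writing $\Sel(X/K)$ for the set of classes of Selmer sections, we have
$$X(K)\subseteq\Sel(X/K)\subseteq S(X/K).$$
Grothendieck's section conjecture says that the three sets are equal. The first is finite by Faltings' theorem \cite{Fa}, so the conjecture predicts that the other two are finite as well. Our main result is the following

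\begin{thm}\label{main}
For every curve $X$ over a number field $K$ the set $\Sel(X/K)$ is finite.
\end{thm}

The closest earlier result is due to Betts and Stix \cite{BS}. Extending the method of Lawrence and Venkatesh, they proved that the image of $\Sel(X/K)$ in $X(K_v)$ is finite for each finite place $v$, provided that $K$ has no CM subfield. This does not bound the number of sections, because a section is not known to be determined by one of its localisations. Porowski \cite{Po} proved that a section is determined by its localisations at a set of places of density one, and we will use his theorem. As far as we know, finiteness was previously available only for special curves whose Selmer sections can be listed, for example by means of a quotient of the Jacobian with finite Mordell--Weil and Tate--Shafarevich groups \cite{St}.

Theorem \ref{main} has a purely Diophantine consequence. As in \cite{St}, we only record the connected components of an adelic point at the infinite places.

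\begin{cor}\label{descent}
Only finitely many adelic points of $X$ survive every torsor over $X$ under a finite group scheme over $K$.
\end{cor}

It also yields a supply of curves whose Selmer sections are all geometric, with no hypothesis on the field, the rank or the Tate--Shafarevich group. Given $x\in X(K)$, embed $X$ into its Jacobian $J$ by $y\mapsto y-x$, and let $X_n\to X$ be the pull-back of multiplication by $n$. The curve $X_n$ has a rational point above $x$.

\begin{cor}\label{covers}
For every $x\in X(K)$ there is an $n_0\geq1$ such that $X_n(K)=\Sel(X_n/K)$ whenever $n_0$ divides $n$.
\end{cor}

The main theorem of the recent preprint \cite{OA} is that the section conjecture holds for all curves over finite extensions of $\Q_p$. It implies that every section over a number field is a Selmer section. We use it only for the next statement, which is immediate from the above.

\begin{cor}
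Granting the main theorem of \cite{OA}, the set $S(X/K)$ is finite for every curve over a number field, and the section conjecture holds for the curves $X_n$ of Corollary \ref{covers}.\qed
\end{cor}

We do not prove that every section of every curve comes from a point; that part of the conjecture remains open.

For real curves, and for finite group actions on complex curves, Wickelgren \cite{Wi} and P\'al \cite{Pa} determined the sections by working in nilpotent quotients of the fundamental group, where the commutator supplies the constraints that are missing in the abelianisation. Our proof follows the same principle, but it needs the whole lower central series at once. Its core is Theorem \ref{rigid}, a non-linear analogue of the lemma of Faltings that a Galois representation is determined up to semi-simplification by finitely many traces of Frobenius. It says that a pro-$\ell$ section is determined by finitely many Frobenius conjugacy classes, provided that the Galois group contains enough elements which are inner to first order. For a Selmer section each of these classes comes from a point over a finite field, so there are only finitely many possibilities.

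Two further results are needed. Inner automorphisms need not occur in the image of Galois, a question studied by Matsumoto \cite{Ma}; Theorem \ref{large} shows that to first order they always occur on some cover. To pass from one prime $\ell$ to the full fundamental group we prove in Theorem \ref{separate} that pro-$\ell$ sections separate points over suitable prime fields. We use the theorems of Faltings on Tate modules, but not the finiteness of $X(K)$.

\begin{cont}
The second section is pure group theory and contains the rigidity theorem. In the third we study the Galois action on the homology of abelian covers, and in the fourth we use it to find a cover to which the rigidity theorem applies. The fifth section is about curves over prime fields. Theorem \ref{main} and its corollaries are proved in the last section.
\end{cont}

\section{Rigidity of nilpotent sections}

\begin{notn}\label{lie}
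Let $\ell$ be an odd prime and let $\Pi$ be the pro-$\ell$ completion of the fundamental group of a closed orientable surface of genus $g\geq2$. Let $\Pi=\Pi_1\supset\Pi_2\supset\cdots$ be its lower central series, and put
$$L_k=\Pi_k/\Pi_{k+1},\qquad L=\bigoplus_{k\geq1}L_k,\qquad H=L_1,\qquad A=\bigoplus_{k\geq0}I^k/I^{k+1},$$
where $I$ is the augmentation ideal of $\Z_\ell[[\Pi]]$. By Labute \cite{La} the Lie algebra $L$ is the quotient of the free Lie algebra on $H$ by the symplectic element $\sum[a_i,b_i]$, each $L_k$ is a free $\Z_\ell$-module, and $A$ is the enveloping algebra of $L$. We write $w^{(k)}$ for the component of degree $k$ of an element $w$.
\end{notn}

\begin{defn}
Let $G$ be a profinite group acting continuously on $\Pi$. Let $\mathfrak g$ be the Lie algebra of the image of $G\to GL(H)$, and let $\cN$ be the kernel of this map. The Johnson homomorphism $\tau:\cN\to\Hom(H,L_2)$ is given by $\tau(\sigma)(x)=\sigma(x)x^{-1}$. Put
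$$U(G)=\{u\in H\otimes\Q\mid\ad u\in\tau(\cN)\otimes\Q\}.$$
We call the action \emph{large} if $\mathfrak g$ contains the identity, $\dim U(G)\geq3$, and there are $\theta\in\mathfrak g$ and $u\in U(G)$ with $\theta u\notin\Q_\ell u$. This property depends only on the image of $G$ in $\mathrm{Aut}(\Pi)$ and is inherited by open subgroups. We say that a cocycle $c:G\to\Pi$ is \emph{trivial at} $\sigma\in G$ if $c(\sigma)=y^{-1}\sigma(y)$ for some $y\in\Pi$.
\end{defn}

\begin{thm}\label{rigid}
Assume that $g\geq4$. Let $G$ be a topologically finitely generated pro-$\ell$ group with a large action on $\Pi$, and let $\mathcal F\subseteq G$ be dense. Then there are an open subgroup $G'\leq G$ and a finite set $T\subseteq\mathcal F\cap G'$ such that every continuous cocycle $G'\to\Pi$ which is trivial at each element of $T$ is a coboundary.
\end{thm}

In the next two lemmas $g\geq4$ and $R=\Z/\ell^r$, and $U\subseteq H_R$ is a free direct summand with basis $u_1,u_2,u_3$. An element of $U$ is primitive if it is not divisible by $\ell$.

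\begin{lemma}\label{free}
The elements $u_1,u_2,u_3$ generate a free subalgebra of $A_R$, and the following hold for $w,w'\in L_R$.
\begin{enumerate}
\item[(a)] If $[u_1,w]+[u_2,w']=0$ then $w,w'\in R\langle u_1,u_2\rangle$.
\item[(b)] If $w=\alpha u_1^k+\beta u_2^k$ with $k\geq2$ then $w=0$.
\item[(c)] If $u\in U$ is primitive and $[u,w]=0$ then $w\in Ru$.
\item[(d)] If $w\in[u_i,L_R]$ for $i=1,2,3$ then $w=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rank of $U^\perp$ is $2g-3>g$, so it contains a symplectic pair $a,b$. Extend $u_1,u_2,u_3$ to a basis of $\langle a,b\rangle^\perp$ and add $a,b$ to it. The defining relation of $A_R$ expresses $ab$ through other words, and the words not containing $ab$ form a basis of $A_R$. This basis is stable under left and right multiplication by the $u_i$. The first claim follows. It also follows that $A_R$ is the direct sum of $B=R\langle u_1,u_2\rangle$ and a free bimodule $B\otimes W\otimes B$. On the latter the map $(w,w')\mapsto[u_1,w]+[u_2,w']$ is injective, as one sees from the terms whose left factor is longest. This proves (a). Part (b) follows from the Poincar\'e--Birkhoff--Witt theorem. In (c) we may assume that $u=u_1$. Then in both (c) and (d) part (a) shows that $w\in R\langle u_1,u_2\rangle\cap R\langle u_1,u_3\rangle=R[u_1]$, and we conclude by (b).
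\end{proof}

Let $\partial$ be the derivation which is multiplication by $k$ in degree $k$. Let $\theta$ be a derivation of $L_R$ of degree zero which vanishes modulo $\ell$ and satisfies $\theta u_1\notin Ru_1$. Let $\mathfrak d$ be the $R$-module spanned by $\partial$, $\theta$ and the $\ad u_i$. We call $D\in\mathfrak d$ \emph{regular} if $D\equiv a\partial+\ad u$ modulo $\ell$ for a unit $a$ and a primitive $u\in U$.

\begin{lemma}\label{linear}
{\rm(i)} A regular derivation is injective on $L/\ell L$.

{\rm(ii)} Let $E$ be an $R$-module and let $\epsilon\mapsto D_\epsilon$ be a linear surjection $E\to\mathfrak d$. Let $\xi:E\to L_R$ be a linear map such that $\xi(\epsilon)\in D_\epsilon(L_R)$ whenever $D_\epsilon$ is regular. Then there is a $w\in L_R$ such that $\xi(\epsilon)\equiv D_\epsilon w$ modulo $\ell$ for all $\epsilon\in E$.
\end{lemma}
\begin{proof}
The top component of an element of the kernel of $a\partial+\ad u$ commutes with $u$. By Lemma \ref{free}(c) the element is a multiple of $u$, so it is zero. This proves (i).

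In (ii) we are free to subtract from $\xi$ a map of the form $\epsilon\mapsto D_\epsilon w$, and we will reduce $\xi$ to zero modulo $\ell$ in this way. Choose $\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3\in E$ mapping to $\partial,\ad u_1,\ad u_2,\ad u_3$. Put $\xi_0=\xi(\epsilon_0)$ and $\xi(\sum c_iu_i)=\sum c_i\xi(\epsilon_i)$. For each unit $a$ and primitive $u$ we can write
\begin{equation}\label{wau}
a\xi_0+\xi(u)=(a\partial+\ad u)w_{a,u}.
\end{equation}
Let $k\geq1$ be a bound for the degrees occurring in the finitely many elements $w_{a,u}$. In degree $k+1$ we have $a\xi_0^{(k+1)}+\xi(u)^{(k+1)}=[u,w^{(k)}_{a,u}]$. Comparing $a=1$ and $a=2$ and using Lemma \ref{free}(d) we get $\xi_0^{(k+1)}=0$. Hence $[u,w^{(k)}_{a,u}]=\xi(u)^{(k+1)}$ is linear in $u$. Put $w_i=w^{(k)}_{1,u_i}$ and $w_{ij}=w^{(k)}_{1,u_i+u_j}$ for $i\neq j$. Then
$$[u_i,w_i-w_{ij}]+[u_j,w_j-w_{ij}]=0,$$
and so $w_i-w_j\in R\langle u_i,u_j\rangle$ by Lemma \ref{free}(a).

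Suppose that $k\geq2$. The element $w_1-w_2=(w_1-w_3)+(w_3-w_2)$ is a combination of words in $u_1,u_2$, each of which omits one of these two letters. It vanishes by Lemma \ref{free}(b). So the $w_i$ have a common value $w$. Then $\xi(u)^{(k+1)}=[u,w]$ for all $u$, and $w^{(k)}_{a,u}=w$ by Lemma \ref{free}(c). Subtracting $\epsilon\mapsto D_\epsilon w$ lowers $k$.

We may therefore assume that $k=1$. Now $w_i-w_j\in Ru_i+Ru_j$, and a comparison of coordinates gives a $w\in H_R$ with $w\equiv w_i$ modulo $Ru_i$ for each $i$. After one more subtraction $w_{a,u}\in Ru$ for all $a$ and $u$. By \eqref{wau} we get $\xi_0=0$ and $\xi(u)=\lambda u$ for a fixed $\lambda\in R$.

Next let $\epsilon\in E$ be such that $D_\epsilon$ is $0$ or $\theta$, and put $z=\xi(\epsilon)$. Such elements generate $E$ together with the $\epsilon_i$. For each unit $a$ and primitive $u$ there is a $w$ with
$$z+\lambda u=(a\partial+D_\epsilon+\ad u)w.$$
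If $w\in Ru$ the right hand side has degree one. Otherwise its top component is a non-zero element of $[u,L_R]$. By Lemma \ref{free}(d) the element $z$ has degree one, and so $w\in Ru$ always holds. Thus
$$z+\lambda u=\mu_{a,u}(a+D_\epsilon)u\qquad(\mu_{a,u}\in R).$$
If $D_\epsilon=0$ this gives $z=0$. If $D_\epsilon=\theta$, let $u$ be $u_1$ or $2u_1$. From $\mu_{1,u}(1+\theta)u=\mu_{2,u}(2+\theta)u$ and $\theta u\notin Ru$ we get $\mu_{1,u}\equiv\mu_{2,u}$ modulo $\ell$. Reducing the same equation modulo $\ell$ gives $\mu_{1,u}\equiv2\mu_{2,u}$. Hence $z+\lambda u_1$ and $z+2\lambda u_1$ vanish modulo $\ell$, and so do $z$ and $\lambda$.
\end{proof}

\begin{notn}
To linearise the problem we use a filtration in the style of Lazard. For an integer $t\geq1$ let
$$\cO=\sum_{k\geq0}\ell^{-kt}I^k\subseteq\Z_\ell[[\Pi]][1/\ell].$$
This ring is stable under $\mathrm{Aut}(\Pi)$. As a filtered module $\Z_\ell[[\Pi]]$ is the product of the free modules $I^k/I^{k+1}$. Therefore $\bigcap_n\ell^n\cO=0$, and sending $\ell^{-kt}y$ to the class of $y\in I^k$ defines a ring isomorphism $\cO/\ell^t\cO\cong A/\ell^tA$. In particular each ring $\cO/\ell^n\cO$ is generated by the elements $\ell^{-t}(x-1)$, where $x$ runs through a finite set of generators of $\Pi$. The subgroups $\Pi\cap(1+\ell^n\cO)$ are open, and $\Pi\subseteq1+\ell^t\cO$.
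\end{notn}

\begin{lemma}\label{leading}
Let $1\neq y\in\Pi$ and let $n$ be maximal with $y-1\in\ell^n\cO$. Then the class of $\ell^{-n}(y-1)$ in $A/\ell^tA$ lies in $L/\ell^tL$.
\end{lemma}
\begin{proof}
Write $y$ as a convergent product of elements $y_k^{\ell^{j_k}}$ with distinct indices $k$, where $y_k\in\Pi_k$ has non-zero image in $L_k/\ell L_k$. As $\ell$ is odd, the binomial theorem gives
$$y_k^{\ell^{j_k}}-1\equiv\ell^{j_k}(y_k-1)\pmod{\ell^{j_k+kt+t}\cO}.$$
Let $n'$ be the minimum of the numbers $j_k+kt$. Then $y-1\in\ell^{n'}\cO$, and the class of $\ell^{-n'}(y-1)$ is $\sum\ell^{j_k+kt-n'}\overline y_k$. It lies in $L/\ell^tL$. It is non-zero modulo $\ell$ because its terms have distinct degrees, so $n'=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Choose $u_1,u_2,u_3\in H\cap U(G)$ spanning a direct summand of $H$ of rank three, and $\theta\in\mathfrak g\cap\ell\End(H)$, such that $\theta u_1\notin\Z_\ell u_1$. Choose $r$ such that this remains true modulo $\ell^r$, and let $R=\Z/\ell^r$. Let $b\geq r$ be so large that $\exp(\ell^b)$ and $\exp(\ell^b\theta)$ lie in the image of $G$ in $GL(H)$, and $\ell^b\ad u_i\in\tau(\cN)$. Put $t=b+r$ and $e=t+b$.

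The elements $\sigma\in G$ with $(\sigma-1)\cO\subseteq\ell^e\cO$ form an open subgroup. For such a $\sigma$ the operator $\ell^{-e}(\sigma-1)$ induces a derivation $D_\sigma$ of $\cO/\ell^r\cO=A_R$, and $\sigma\mapsto D_\sigma$ is a locally constant homomorphism. Its image contains $\mathfrak d$. Indeed, if $\sigma$ acts on $H$ as $\exp(\ell^b\theta)$, then $\sigma\equiv1+\ell^b\theta$ on $\cO/\ell^t\cO$, and so the derivation attached to $\sigma^{\ell^t}$ is $\theta$. We obtain $\partial$ in the same way. If $\sigma\in\cN$ and $\tau(\sigma)=\ell^b\ad u_i$, then
$$\ell^{-t}(\sigma(x)-x)\equiv\ell^{t}\cdot\ell^{-2t}(\sigma(x)x^{-1}-1)\pmod{\ell^{2t}\cO}$$
for $x\in\Pi$, and since $2t=e+r$ we get $D_\sigma=\ad u_i$.

Let $G'$ be the pre-image of $\mathfrak d$, and let $E$ be the largest abelian quotient of $G'$ killed by $\ell^r$. It is finite. Let $T\subseteq\mathcal F\cap G'$ be a finite set mapping onto $E$, and fix $\sigma_0\in T$ with $D_{\sigma_0}$ regular.

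Let $c$ be a cocycle which is trivial at the elements of $T$. Passing to a cohomologous cocycle we may assume that $c(\sigma_0)=1$. Suppose that $c$ is not identically $1$, and let $n\geq t$ be maximal with $c(G')\subseteq1+\ell^n\cO$. By Lemma \ref{leading} and the cocycle relation, $\sigma\mapsto\ell^{-n}(c(\sigma)-1)$ induces a linear map $\xi:E\to L_R$. It is non-zero modulo $\ell$.

Let $\sigma\in T$ be such that $D_\sigma$ is regular, and write $c(\sigma)=y^{-1}\sigma(y)$. If $y\neq1$ write $y-1=\ell^mw$ with $w\in\cO\setminus\ell\cO$. Then
$$c(\sigma)-1=y^{-1}(\sigma-1)(y-1)\equiv\ell^{m+e}D_\sigma w\pmod{\ell^{m+e+r}\cO}.$$
By Lemmas \ref{leading} and \ref{linear}(i) the element $D_\sigma w$ is non-zero modulo $\ell$. Hence $m+e\geq n$ and $\xi(\sigma)\in D_\sigma(L_R)$. The last relation is obvious if $y=1$. So Lemma \ref{linear}(ii) gives a $w_0\in L_R$ with $\xi(\sigma)\equiv D_\sigma w_0$ modulo $\ell$ for all $\sigma\in G'$. As $\xi(\sigma_0)=0$, Lemma \ref{linear}(i) shows that $w_0$, and hence $\xi$, vanishes modulo $\ell$. This is a contradiction.
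\end{proof}

\section{The Galois action on the Alexander module}

\begin{notn}\label{tate}
In this section and the next, $X$ is a curve of genus $g$ over a number field $K$, with Jacobian $J$, and $s$ is a Selmer section. By a cover we mean a connected finite \'etale cover of $X_{\overline K}$. The corresponding open subgroup $\Delta$ of $\pi_1(X_{\overline K})$ is normalised by $s(G_{K'})$ for some finite extension $K'/K$. Then $\Delta\cdot s(G_{K'})$ defines a model of the cover over $K'$, and $s$ restricts to a Selmer section of this model.

For a prime $\ell$ let $\Pi$ be the maximal pro-$\ell$ quotient of $\pi_1(X_{\overline K})$, with $G_K$ acting through $s$. Thus $H=T_\ell J$, and $\cN$ is the kernel of $G_K\to GL(H)$. We recall two facts about an abelian variety $B$ over $K$. By Faltings \cite{Fa} the representation $V_\ell B$ is semi-simple with commutant $\End(B)\otimes\Q_\ell$. By Bogomolov \cite{Bo} its image contains an open subgroup of the scalars $\Z_\ell^*$. The latter implies, by Sah's lemma, that a non-zero class in $H^1(K,V_\ell B)$ has non-zero restriction to the kernel of the representation.
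\end{notn}

\begin{defn}
A finite place of $\overline K$ is \emph{mixed} for $X$ if the stable reduction there has a cycle in its dual graph and a component of positive geometric genus. An odd prime $\ell$ is \emph{admissible} for $X$ if there is a mixed place not dividing $\ell$, and no open subgroup of $G_K$ stabilises a line in $V_\ell J$.
\end{defn}

\begin{lemma}\label{admissible}
There is a cover of $X$ all of whose covers have an admissible prime.
\end{lemma}
\begin{proof}
Fix a finite place. By \cite[Theorem 0.2]{Ta2} some cover has singular stable reduction there. Let $m\geq5$ be a prime different from the residue characteristic. Surface groups are residually $m$-finite, so there is a further Galois cover, whose group $Q$ is an $m$-group, in which all vanishing cycles have non-trivial monodromy. By the Riemann--Hurwitz formula all components of its stable reduction have positive genus. A vanishing cycle $\gamma$ has a homologically non-trivial lift to the intermediate cover attached to $\langle\gamma\rangle\leq Q$, so the dual graph of the latter has a cycle. A place is mixed exactly when the toric and the abelian rank of the Jacobian are both positive, and these ranks do not decrease in covers. So our place is mixed for the Galois cover and for all of its covers.

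It remains to satisfy the condition on lines. Let $B$ be a simple factor of a Jacobian over $\overline K$, let $E$ be the centre of $\End(B)\otimes\Q$, and let $r^2$ be the dimension of this division algebra over $E$. If an open subgroup stabilises a line in $V_\ell B$, then by Faltings' theorem $E$ has a completion equal to $\Q_\ell$ and $\dim_EH_1(B,\Q)=r$. This dimension is divisible by $r^2$, so $r=1$ and $E$ is a CM field. Take a Galois number field containing all the centres $E$. If $\ell$ is unramified in it and its Frobenius class is that of complex conjugation, then no CM subfield has a completion equal to $\Q_\ell$. There are infinitely many such primes.
\end{proof}

\begin{notn}
Assume for the rest of this section that $\ell$ is admissible for $X$. Let $\cR=\Z_\ell[[H]][1/\ell]$. This is a regular domain of dimension $2g$. Let $F$ be its fraction field and $\mathfrak m$ its augmentation ideal. We regard continuous characters $\chi:H\to\Ql^*$ as points of $\mathrm{Spec}(\cR)$; those of finite order are Zariski dense. Put $\MM=\cR\otimes_{\Z_\ell[[\Pi]]}I$. Fox calculus gives exact sequences
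\begin{equation}\label{fox}
0\to\cR\to\cR^{2g}\to\MM\to0,\qquad0\to\HH\to\MM\to\mathfrak m\to0,
\end{equation}
where the entries of the first map generate $\mathfrak m$, and $\HH=\Pi_2^{ab}[1/\ell]$ is the Alexander module. Both $\MM$ and $\HH$ are locally free away from $\mathfrak m$ and have depth at least two at $\mathfrak m$, so they are reflexive. The group $G_K$ acts semi-linearly on the second sequence, and $\cN$ acts linearly. At a point $\chi\neq1$ we get an exact sequence
\begin{equation}\label{fibre}
0\longrightarrow H_\chi\longrightarrow M_\chi\longrightarrow\Ql\longrightarrow0,
\end{equation}
where $H_\chi=H_1(\Pi,\chi)$ has dimension $2g-2$. If $\chi$ has finite order then $H_\chi$ is the $\chi$-eigenspace in the homology of any abelian cover of $\ell$-power degree on which $\chi$ becomes trivial.

Fix an integer $e\geq1$ and let $\cN'$ be the closed subgroup generated by the $e$-th powers in $\cN$. It is normal in $G_K$.
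\end{notn}

\begin{lemma}\label{nodivisor}
No non-zero effective divisor on $\mathrm{Spec}(\cR)$ is stable under $G_K$.
\end{lemma}
\begin{proof}
Such a divisor is stable under multiplication by an integer $1+\ell^j$ on $H$. By a theorem of Esnault and Kerz \cite[Main Theorem]{EK}, a closed set with this property is a finite union of translates, by characters of finite order, of the character groups of torsion-free quotients of $H$. A component of codimension one thus determines a line in $V_\ell J$. This line is stable under an open subgroup, which is excluded.
\end{proof}

\begin{lemma}\label{indec}
Let $k/\Q_\ell$ be finite and let $\widehat\cR$ be the completion of $\cR\otimes k$ at $\mathfrak m$. Then $\HH\otimes\widehat\cR$ is an indecomposable module.
\end{lemma}
\begin{proof}
We work over $\widehat\cR$ throughout. By \eqref{fox} the local cohomology $H^i_{\mathfrak m}(\HH)$ is $k$ for $i=2$ and $i=2g-1$, and zero for the other $i<2g$. In a non-trivial decomposition one summand $P$ has $H^2_{\mathfrak m}(P)=0$. Then $P$ has projective dimension at most one, and by local duality $\mathrm{Ext}^1(P,\widehat\cR)$ is $k$ or $0$. In the first case the minimal presentation of $P$ has a single relation, whose entries generate $\mathfrak m$. So $P$ has rank at least $2g-1$, which is too large. In the second case $P$ is free. Now $\HH$ is a quotient of $\ker(\widehat\cR^{2g}\to\mathfrak m)$. Every linear form on this kernel extends to $\widehat\cR^{2g}$, because $\mathrm{Ext}^1(\mathfrak m,\widehat\cR)=0$, and hence takes values in $\mathfrak m$. So $\HH$ has no non-zero free summand.
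\end{proof}

\begin{lemma}\label{nonscalar}
The group $\cN'$ does not act on $\HH$ by scalars.
\end{lemma}
\begin{proof}
Suppose that it does. The image of $\cN$ in $PGL(\HH\otimes F)$ has finite exponent, so it is finite. After enlarging $K$ we may assume that $\cN$ acts by scalars and that $X$ has stable reduction at a mixed place $v\nmid\ell$. Let $\iota$ be an element of the inertia group at $v$ with non-trivial image in $\Z_\ell(1)$. The first homology $H'$ of the geometric special fibre is a torsion-free quotient of $H$ on which $\iota$ acts trivially. So $\iota$ acts linearly on $\HH'=\HH\otimes\cR'$, where $\cR'=\Z_\ell[[H']][1/\ell]$.

A character $\chi\neq1$ of $H'$ of finite order defines an \'etale cover of the stable model over the strict henselisation, and the point $x_v$ lifts to it. By the Picard--Lefschetz formula $\iota$ is unipotent on $H_\chi$. The rank of $\iota-1$ on $H_\chi$ is the multiplicity of $\chi$ in the first homology of the dual graph of this cover, which is
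$$\#\{\text{nodes}\}-\#\{\text{components on whose normalisation $\chi$ is trivial}\}.$$
Let $\chi_0$ be a character of order $\ell$ which comes from the dual graph. Some component has positive genus, so the generic rank of $\iota-1$ on $\HH'$ is strictly greater than its rank at $\chi_0$.

Choose $h\in G_K$ which fixes $\chi_0$ and acts on the homology of the corresponding cover, and hence on $H$, by a scalar $\lambda$ of infinite order. The commutator of $h$ and $\iota$ lies in $\cN$, so $h\iota h^{-1}$ is a scalar multiple of $\iota$ on $\HH'$. Both operators are unipotent on the generic fibre, so the scalar is $1$. Let $\mathfrak n\subset\cR'$ be the maximal ideal of $\chi_0$. The element $h$ acts on $\mathfrak n^j\HH'/\mathfrak n^{j+1}\HH'$ by $\lambda^{j+1}$. Hence the $\mathfrak n$-adic completion of $\HH'$ is freely generated by the $\lambda$-eigenspace of $h$, which maps isomorphically onto the fibre at $\chi_0$. Since $\iota$ preserves this eigenspace, its matrix is constant. So the generic rank of $\iota-1$ equals its rank at $\chi_0$, a contradiction.
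\end{proof}

\begin{prop}\label{generic}
For all $\chi$ in a non-empty Zariski open set the following hold.
\begin{enumerate}
\item[(i)] As a representation of $\cN'$, the space $H_\chi$ is a sum of copies of one irreducible representation of dimension at least two.
\item[(ii)] The space $M_\chi$ has no non-zero $\cN'$-invariant vector.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal A$ be the $F$-span of $\cN'$ in $\End(\HH\otimes F)$. Over a dense open set the $\cR$-span of $\cN'$ is a sub-bundle of $\End(\HH)$, whose fibre at $\chi$ is the span of $\cN'$ in $\End(H_\chi)$. If $\chi$ has finite order, its stabiliser in $G_K$ acts semi-simply on $H_\chi$ by Faltings' theorem, and hence so does the normal subgroup $\cN'$. By density $\mathcal A$ is semi-simple.

Let $\mathcal Z$ be the intersection of the centre of $\mathcal A$ with $\End(\HH)$. It is a finite reflexive $\cR$-algebra. Its discriminant divisor is stable under $G_K$, so it is zero by Lemma \ref{nodivisor}. Thus $\mathcal Z$ is \'etale in codimension one, hence normal, and hence \'etale over $\cR$ by purity of the branch locus. For suitable $k$ the algebra $\mathcal Z\otimes\widehat\cR$ is therefore a product of copies of $\widehat\cR$. By Lemma \ref{indec} there is only one factor. So $\mathcal A$ is central simple over $F$, and $\mathcal A\neq F$ by Lemma \ref{nonscalar}. Specialising gives (i).

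In particular $\HH\otimes F$ has no non-zero invariant vector. If $\MM\otimes F$ had one, there would be a unique $\cN'$-invariant vector mapping to $1\in F$. It would be fixed by $G_K$, so its polar divisor would vanish by Lemma \ref{nodivisor}. It would then lie in the reflexive module $\MM$. This is impossible, since the image of $\MM$ is $\mathfrak m$. Specialising gives (ii).
\end{proof}

\section{Covers with large Galois action}

\begin{notn}\label{cyclic}
Let $\chi\neq1$ be a character of $H$ of finite order. Let $Y$ be the corresponding cyclic cover, $\Gamma$ its group, $\Pi_Y\leq\Pi$ the kernel of $\chi$, and $H_Y=\Pi_Y^{ab}$. The stabiliser $G_\chi\leq G_K$ of $\chi$ acts on $\Pi_Y$. Let $\cN_Y\leq\cN$ be the kernel of its action on $H_Y$. Choose $\gamma\in\Pi$ generating $\Gamma$, and for $\sigma\in G_\chi$ let $u_\sigma\in H_Y$ be the class of $\sigma(\gamma)\gamma^{-1}$.

The vector $\gamma-1\in M_\chi$ has non-zero image in $\Ql$, and $\sigma(\gamma-1)-(\gamma-1)$ is the component of $u_\sigma$ in $H_\chi$. If $\chi$ satisfies Proposition \ref{generic}(ii) then \eqref{fibre} does not split, so this cocycle is not a coboundary. By Sah's lemma, as in \ref{tate}, we conclude in this case that
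\begin{equation}\label{nonzero}
\text{the component of $u_\sigma$ in $H_\chi$ is non-zero for some $\sigma\in\cN_Y$.}
\end{equation}
\end{notn}

Let $\mathcal K_X$ be a canonical divisor. We call a point $x$ \emph{subcanonical} if $(2g-2)x-\mathcal K_X$ is a torsion point of $J$. Such a point, over any extension of $K$, is algebraic over $K$.

\begin{prop}\label{subcan}
Some cover of $X$ has an admissible prime and no subcanonical points.
\end{prop}
\begin{proof}
Replace $X$ by the cover in Lemma \ref{admissible}. By Raynaud's theorem \cite{Ra}, a curve in an abelian variety which is not a translate of an elliptic curve contains only finitely many torsion points. So $X$ has finitely many subcanonical points. Covering maps take subcanonical points to subcanonical points. It is therefore enough to find, for each $x\in X(\overline K)$, a cover with no subcanonical point above $x$. Enlarge $K$ so that $x$ is rational, take $s=s_x$, and choose $\chi$ satisfying \eqref{nonzero}. The cocycle $\sigma\mapsto u_\sigma$ is the Kummer class of the difference of two points of $Y$ above $x$, so this difference is not torsion. As $\Gamma$ is transitive on the fibre, no point of the fibre is subcanonical.
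\end{proof}

\begin{lemma}\label{det}
Assume that $X$ has a rational point and no subcanonical points. Then there is a non-zero continuous homomorphism $\kappa:\cN\to H$ such that
$$\det(\sigma\mid H_\chi)=\chi(\kappa(\sigma))$$
for all $\sigma\in\cN$ and all $\chi\neq1$ of finite order.
\end{lemma}
\begin{proof}
Let $x_0\in X(K)$. Let $\kappa\in H^1(K,H)$ be the sum of $2g-2$ times the difference of $s$ and $s_{x_0}$, and the Kummer class of $(2g-2)x_0-\mathcal K_X$. Its localisation at a finite place $v$ is the Kummer class of $(2g-2)x_v-\mathcal K_X$. For $v\mid\ell$ this class is not torsion, so the restriction of $\kappa$ to $\cN$ is non-zero by \ref{tate}.

Over the fixed field of $G_\chi$ extend $\chi$ to the arithmetic fundamental group by making it trivial on $s(G_\chi)$. Consider a place $v\nmid\ell$ of this field where $X$ has good reduction, with residue field $\F_q$. Then $\chi$ is a character of the divisor class group of the reduction, trivial on the reduction of $x_v$. The determinant of Frobenius on $H^1(X_{\overline K},\chi)$ is the top coefficient of the $L$-function of $\chi$. By the Riemann--Roch theorem this is
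$$\sum_{D\geq0,\ \deg D=2g-2}\chi(D)=q^{g-1}\chi(\mathcal K_X)=q^{g-1}\chi(\mathcal K_X-(2g-2)x_v).$$
The cyclotomic character is trivial on $\cN$. So the claim follows from the Chebotarev density theorem, after possibly changing the sign of $\kappa$.
\end{proof}

\begin{lemma}\label{jordan}
For every $n$ there is an $e\geq1$ with the following property. If a subgroup of $GL_n(\Ql)$ acts semi-simply, then the Zariski closure of the group generated by its $e$-th powers is the product of its centre and a connected semi-simple group.
\end{lemma}
\begin{proof}
Let $\mathbf G$ be the Zariski closure of the given group. Write $\mathbf G^\circ=\mathbf T\mathbf S$, with $\mathbf T$ a central torus and $\mathbf S$ connected semi-simple. The elements which act trivially on $\mathbf T$ and by inner automorphisms on $\mathbf S$ form a subgroup whose index is bounded in terms of $n$. This subgroup is $\mathbf C\mathbf S$, where $\mathbf C$ is the centraliser of $\mathbf G^\circ$. The group $\mathbf C$ is the product of $\mathbf T$ and a finite group, so by Jordan's theorem it has an abelian subgroup $\mathbf Z$ of bounded index. For a suitable $e$, depending only on $n$, the closure in the statement lies in $\mathbf Z\mathbf S$. It contains $\mathbf S$, so the claim follows.
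\end{proof}

\begin{thm}\label{large}
For every Selmer section $s$ of $X$ there are a cover $Y$ of genus at least four, a finite extension $K'/K$ and an odd prime $\ell$ such that the action of $G_{K'}$ through $s$ on the pro-$\ell$ fundamental group of $Y$ is large.
\end{thm}
\begin{proof}
By Proposition \ref{subcan} we may assume that $X$ has a rational point, an admissible prime $\ell$ and no subcanonical points. Define $\cN'$ using the integer $e$ of Lemma \ref{jordan} for $n=8g$. Let $0\neq f\in\cR$ be such that Proposition \ref{generic} holds whenever $f(\chi)\neq0$. Choose a surjection $\lambda:H\to\Z_\ell$ such that $\lambda\circ\kappa\neq0$ and the lowest homogeneous term of $f$ at $\mathfrak m$ does not vanish at $\lambda$. Let $\Xi$ be the group of characters of finite order which factor through $\lambda$. By the Weierstrass preparation theorem only finitely many of them are zeros of $f$. For the trivial character put $H_1=H\otimes\Ql$.

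Let $d=(2g)!$ and $d'=d/(2g-2)$. For an irreducible representation $W$ of $\cN'$ of dimension at most $2g$ put
$$\mu(W)=(\det W)^{d/\dim W}.$$
If $\chi\in\Xi$ and $W\subseteq H_\chi$, then $\mu(W)=(\chi\circ\kappa)^{d'}$ with finitely many exceptions, by Proposition \ref{generic}(i) and Lemma \ref{det}. So in all cases the quotient of these two characters lies in a fixed finite set $\mathcal M$.

Let $\chi\in\Xi$ have large order and let $W$ be the irreducible constituent of $H_\chi$. We claim that $W$ does not occur in $H_{\chi_1}\otimes H_{\chi_2}\otimes H_{\chi_3}$ when $\chi_i\in\Xi$ and $\chi_1\chi_2\chi_3=1$. Otherwise $W$ occurs in $W_1\otimes W_2\otimes W_3$ for irreducible $W_i\subseteq H_{\chi_i}$. Apply Lemma \ref{jordan} to the action of $\cN$ on $H_\chi\oplus H_{\chi_1}\oplus H_{\chi_2}\oplus H_{\chi_3}$. On the Zariski closure of $\cN'$, each character $\mu$ is trivial on the semi-simple factor and is the $d$-th power of the central character on the centre. Hence $\mu(W)=\mu(W_1)\mu(W_2)\mu(W_3)$, and $(\chi\circ\kappa)^{d'}$ is a product of three elements of $\mathcal M$. But $\lambda(\kappa(\cN'))$ is open in $\Z_\ell$, so the order of this character tends to infinity with the order of $\chi$. This proves the claim.

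Let $Y$ be the cover attached to such a $\chi$; its genus is at least four. We use the notation of \ref{cyclic}. Let $\tau$ be the Johnson homomorphism of $\Pi_Y$, let $V$ be its target tensored with $\Q$, and let $V'\subseteq V$ be the span of $\tau(\cN_Y)$. The space $V'$ is stable under $\cN'$. By the Weil pairing $V$ is a quotient of $H_Y^{\otimes3}\otimes\Q$ as a representation of $\cN'\times\Gamma$. So it is semi-simple, and by the claim $W$ does not occur in $V^\Gamma\otimes\Ql$.

Let $c_\gamma$ denote conjugation by $\gamma$ on $\Pi_Y$. For $\sigma\in\cN_Y$ the automorphism $\sigma c_\gamma\sigma^{-1}c_\gamma^{-1}$ is conjugation by $\sigma(\gamma)\gamma^{-1}$. Therefore
$$(1-\gamma)\tau(\sigma)=\ad u_\sigma.$$
It follows that $V'\subseteq V^\Gamma\oplus\ad((1-\gamma)H_Y\otimes\Q)$. By \eqref{nonzero} the projection of $V'\otimes\Ql$ to $\ad(H_\chi)$ is non-zero. So the $W$-isotypic part of $V'\otimes\Ql$ is non-zero, and it lies in the second summand. We conclude that the space $U=U(G_\chi)$ attached to the action on $\Pi_Y$ satisfies $W\subseteq U\otimes\Ql$.

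The character $\mu(W)$ is non-trivial of $\ell$-power order, so it is not defined over $\Q_\ell$. Hence $U\otimes\Ql$ contains two non-isomorphic conjugates of $W$, and $\dim U\geq4$. By Lemma \ref{jordan} the identity component of the Zariski closure of $\cN'$ acts irreducibly on $W$. As $\dim W\geq2$, no open subgroup of $G_\chi$ acts on $U$ by scalars. Together with Bogomolov's theorem this shows that the action is large.
\end{proof}

\section{Separating points over prime fields}

For a geometrically connected variety over $\F_p$ we form the geometrically pro-$\ell$ fundamental group as in the introduction. We write $x\sim x'$ if two rational points have conjugate Frobenius elements in this group.

\begin{thm}\label{separate}
Fix $g\geq2$, an odd prime $\ell$ and $c>0$. Let $p$ be a sufficiently large prime such that $p-1$ is divisible by a power of $\ell$ which is at least $p^c$. Let $C$ be a curve of genus $g$ over $\F_p$ whose Jacobian has rational $\ell$-torsion. Then $x\sim x'$ implies $x=x'$ for $x,x'\in C(\F_p)$.
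\end{thm}

The first step uses the trace formula in the way introduced by Tamagawa \cite{Ta1}. It produces a permutation which preserves power residue symbols. On the affine line such permutations are affine maps, by theorems of Carlitz and McConnel \cite{Mc}; we prove a substitute in higher genus. Put $\Omega=C(\F_p)$.

\begin{lemma}\label{perm}
If $x\sim x'$ then there is a permutation $\phi$ of $\Omega$ such that $\phi x=x'$ and:
\begin{enumerate}
\item[(i)] $\phi y\sim y$ for all $y\in\Omega$;
\item[(ii)] if $D$ is a divisor supported on $\Omega$, with $D=\mathrm{div}(f)$ and $\phi D=\mathrm{div}(f')$, then the class of $f(y)/f'(\phi y)$ in $\F_p^*\otimes\Z_\ell$ is the same for all $y\in\Omega$ outside the support of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_n$ be the variety of $n$-tuples of distinct points of $C$, let $P_n$ be its geometrically pro-$\ell$ fundamental group, and let $\pi:C_{n+1}\to C_n$ forget the last point. Let $\rho$ be a $\Ql$-representation of a finite quotient of $P_{n+1}$. The sheaves $R^i\pi_!\rho$ are lisse, as $\rho$ is tame along the boundary in $C_n\times C$. Geometrically the reduction of $\rho$ is a successive extension of constant sheaves, and so are the sheaves $R^i\pi_!\F_\ell$. Hence the $R^i\pi_!\rho$ are representations of $P_n$.

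Let $\mathbf x\sim\mathbf x'$ in $C_n(\F_p)$. By the trace formula, the sums of the traces of Frobenius in $\rho$ over the rational points of $\pi^{-1}(\mathbf x)$ and of $\pi^{-1}(\mathbf x')$ agree. This holds for all $\rho$, so the two fibres give the same multiset of conjugacy classes in $P_{n+1}$. Thus for each $y\in\Omega$ not in $\mathbf x$ there is a $y'$ with $(\mathbf x,y)\sim(\mathbf x',y')$. By induction we get two enumerations of $\Omega$, starting with $x$ and $x'$, which are equivalent in $C_n$ for $n=|\Omega|$. They define $\phi$, and (i) follows by projection.

Let $\Sigma$ be the support of $D$ and let $y\neq y_0$ lie in $\Omega\setminus\Sigma$. Consider the extension
$$0\to\Z_\ell(1)\to H^1(\overline C\setminus\Sigma,\{y,y_0\};\Z_\ell(1))\to H^1(\overline C\setminus\Sigma,\Z_\ell(1))\to0.$$
By weights, the Kummer class of $f$ is the only Frobenius invariant class on the right with residue $D$. Its boundary in $H^1(\F_p,\Z_\ell(1))=\F_p^*\otimes\Z_\ell$ is $f(y)/f(y_0)$. As the points vary, the middle term forms a lisse sheaf on $C_n$. Its geometric monodromy is trivial on $\Z_\ell(1)$, on $H^1(\overline C,\Z_\ell(1))$ and on the residues. So it is a representation of $P_n$, and its stalks at the two enumerations are isomorphic compatibly with Frobenius and with these three pieces. This gives (ii).
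\end{proof}

The next lemma is a variant of Castelnuovo's argument. Its curves may be singular and of any genus.

\begin{lemma}\label{castel}
Let $\nu\geq1$ and $r\geq3$ be integers. Let $Z_1,Z_2\subset\mathbb P^{r-1}$ be integral non-degenerate curves over an algebraically closed field, of degrees $e_1\leq e_2\leq\nu(r-1)$. If they lie on the same hypersurfaces of degree $64\nu$ then $Z_1=Z_2$.
\end{lemma}
\begin{proof}
Suppose that $Z_1\neq Z_2$. The generic hyperplane meets them in disjoint sets of $e_1$ and $e_2$ points. Each set spans the hyperplane and is permuted transitively by the Galois group. Averaging over the conjugates of a basis, we see that every subset containing at least a quarter of one of these sets has rank at least $(r-1)/4$. So three quarters of each set can be covered by at most $4\nu$ disjoint linearly independent subsets. A point outside a linearly independent set is separated from it by a form of degree at most two. We therefore have at least $3e_1/2$ points which impose independent conditions on forms of any degree $m\geq16\nu$.

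The Hilbert function $h$ of $Z_1\cup Z_2$ thus satisfies $h(m)-h(m-1)\geq3e_1/2$ for $m\geq16\nu$. Hence $h(64\nu)\geq72\nu e_1$. By assumption $h(64\nu)$ is also the value of the Hilbert function of $Z_1$, which is at most $64\nu e_1+1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{separate}]
We may assume that $c\leq1/2$. Choose $\ell^a$ dividing $p-1$ with $p^c\leq\ell^a<\ell p^c$, put $d=(p-1)/\ell^a$, and fix an integer $k\geq4g/c$. Implied constants depend only on $g$, $\ell$, $c$ and $k$. We will show that the permutation $\phi$ of Lemma \ref{perm} is the identity.

We regard $k$-element subsets $D\subseteq\Omega$ as divisors. The pair of linear equivalence classes of $D$ and $\phi D$ takes $O(p^{2g})$ values. So it is constant on a family $\mathcal D$ of such subsets with
\begin{equation}\label{many}
|\mathcal D|\gg p^{k-2g}.
\end{equation}
The union $\Omega'$ of these subsets has $\gg p^{1-c/2}$ elements. Fix $D_0\in\mathcal D$, and choose functions $f_D,f'_D$ with divisors $D-D_0$ and $\phi D-\phi D_0$. Put $F_D=f_D^d$. By Lemma \ref{perm}(ii) there is a non-zero constant multiple $F'_D$ of $(f'_D)^d$ with
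$$F_D(y)=F'_D(\phi y)\qquad(y\in\Omega\setminus D_0).$$
A polynomial of degree $m$ in the $F_D$, or in the $F'_D$, is either zero or has at most $mkd$ zeros. Since $d=o(p)$, the two families satisfy the same polynomial relations of degree at most $192k$. In particular their spans have the same dimension $r$.

We claim that $r>d/2$. The $F_D$ span a linear series of degree $kd<p$. Its Wronskian is therefore non-zero \cite{SV}, and the total weight of its ramification points is $r(kd+(r-1)(g-1))$. At each point of $\Omega'\setminus D_0$ some $F_D$ vanishes to order $d$, so the weight there is at least $d-r+1$. If $r\leq d/2$ we get $|\Omega'|\ll d\leq p^{1-c}$, which is false for large $p$.

By Lemma \ref{castel} with $\nu=3k$, the two families define maps from $C$ to $\mathbb P^{r-1}$ with the same image. Let $Z$ be its normalisation. Both maps $C\to Z$ are tame, since their degrees are less than $p$. If the first had degree at least two, then at most $2g+2$ of its fibres would be single points. Each $D\setminus D_0$ is the zero set of $F_D$, and hence a union of fibres. So we would have $|\mathcal D|\ll p^{k/2}$, contrary to \eqref{many}. The same argument applies to the second map. Hence there is an automorphism $\alpha$ of $C$ over $\F_p$ with $F'_D\circ\alpha=F_D$ for all $D\in\mathcal D$.

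The permutation $\psi=\alpha^{-1}\phi$ again has property (ii) of Lemma \ref{perm}, and it preserves each set $D\setminus D_0$. If $\psi$ has $n$ fixed points, then it has $O(\max(n,\sqrt p)^k)$ stable subsets of size at most $k$. So $n\gg p^{1-c/2}$ by \eqref{many}.

Suppose that $\psi y\neq y$ for some $y$. Let $\mathcal J$ be the group of rational points of the generalised Jacobian with modulus $y+\psi y$. It contains $\F_p^*$, where the divisor of a function $f$ corresponds to $f(y)/f(\psi y)$. Choose a fixed point $y_0$, and let $B\leq\mathcal J$ be generated by the differences of the other fixed points. These points lie in a single coset of $B$, so Weil's bound for character sums gives
$$n-1\leq|\Omega|/[\mathcal J:B]+2g\sqrt p.$$
Hence $[\mathcal J:B]\ll p^{c/2}$, and this index is less than $\ell^a$ for large $p$. So $B\cap\F_p^*$ is not killed by $d$. In other words there is a function $f$, whose divisor is supported on fixed points other than $y_0$, with $f(y)^d\neq f(\psi y)^d$. This contradicts property (ii) for $f'=f$ at the points $y$ and $y_0$.

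Therefore $\phi=\alpha$ on $\Omega$. Let $J$ be the Jacobian of $C$. Differences of rational points generate $J(\F_p)$, again by Weil's bound. So by Lemma \ref{perm}(i) the automorphism $\alpha$ acts trivially on $J(\F_p)\otimes\Z_\ell=H^1(\F_p,T_\ell J)$, and in particular on $J[\ell]$. As $\ell\geq3$ and $g\geq2$, this forces $\alpha=1$.
\end{proof}

\section{The finiteness theorem}

\begin{notn}\label{delta}
Let $X$ again be a curve over a number field $K$. Two Selmer sections $s,s'$ have a difference
$$\delta(s,s')\in H^1(K,TJ)=\prod_mH^1(K,T_mJ),$$
where $m$ runs through the primes. Its localisation at a finite place $v$ is the Kummer class of $x'_v-x_v$. The local Kummer maps are injective, so if $\delta(s,s')=0$ then $s$ and $s'$ are conjugate at every finite place. By Porowski's theorem \cite[Theorem 1.1]{Po}, recalled in the introduction, they are then conjugate. The torsion subgroup of $H^1(K,T_mJ)$ is $J(K)[m^\infty]$, and the product of these groups is finite.
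\end{notn}

\begin{prop}\label{link}
Let $\ell$ be an odd prime such that $J[\ell]$ is rational over $K$. If two Selmer sections $s,s'$ have conjugate pro-$\ell$ truncations, then $\delta(s,s')$ is torsion.
\end{prop}
\begin{proof}
Otherwise some component $\delta_m$ is not torsion, and necessarily $m\neq\ell$. By \ref{tate} it restricts to a homomorphism with infinite pro-$m$ image on the kernel of $G_K\to GL(T_mJ)$. So there is a $\sigma$ in this kernel which fixes $\mu_{\ell^\infty}$ and satisfies $\delta_m(\sigma)\not\equiv0$ modulo $m^j$ for some $j$. Let $M/K$ be the finite Galois extension cut out by $J[m^j]$ and a cocycle representing $\delta_m$ modulo $m^j$. Let $K'$ be the subfield of $M$ fixed by $\sigma$.

The extension $M(\mu_{\ell^a})/K'$ is abelian, and its conductor divides a fixed ideal times $\ell^a$. By the theorem of Weiss \cite{We} (see also \cite[Theorem 1.1]{TZ}), the least prime of $K$ of degree one whose Frobenius class in $M(\mu_{\ell^a})$ is that of $\sigma$ has norm bounded by a polynomial in the norm of this conductor. So there are a constant $b$ and, for each $a\geq1$, a place $v$ with residue field $\F_p$ and this Frobenius class, such that
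$$\ell^a\mid p-1,\qquad p\leq\ell^{ab}.$$
For large $a$ the curve has good reduction at $v$ and $p\neq m$. The class $\delta_m$ is non-zero at $v$, so $x_v$ and $x'_v$ have distinct reductions. On the other hand these reductions have conjugate pro-$\ell$ Frobenius elements, by specialisation. This contradicts Theorem \ref{separate} with $c=1/b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $s_1,s_2,\ldots$ are pairwise non-conjugate Selmer sections. A finite \'etale cover of $X$ spreads out away from a finite set of places, and its fibres over local points are unramified outside this set. So by Hermite's theorem the Selmer sections have only finitely many images modulo each open characteristic subgroup of $\pi_1(X_{\overline K})$. Passing to a subsequence we may assume that the $s_n$ converge uniformly to a section $s$, and that none of them is conjugate to $s$. The section $s$ is a Selmer section because the spaces $X(K_v)$ are compact.

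The sections $s_n$ and $s$ remain non-conjugate over any finite extension of $K$. This is the standard consequence of the fact that no non-trivial element of $\pi_1(X_{\overline K})$ is fixed by an open subgroup of $s(G_K)$; such an element would give a non-zero invariant vector in the Tate module of some cover, contrary to weights. We may also replace $X$ by any cover as in \ref{tate}, since the open subgroup $\Delta\cdot s(G_{K'})$ contains $s_n(G_{K'})$ for large $n$. By Theorem \ref{large} we may therefore assume that $g\geq4$, that $G_K$ has a large action on $\Pi$ through $s$ for an odd prime $\ell$, and that $J[\ell]$ is rational.

Let $G$ be the Galois group of the maximal pro-$\ell$ extension of $K$ unramified outside $\ell$ and the places of bad reduction. It is topologically finitely generated. The action on $\Pi$ factors through $G$, and so do the cocycles $c_n:G_K\to\Pi$ given by $c_n(\sigma)=s_n(\sigma)s(\sigma)^{-1}$. The set $\mathcal F\subseteq G$ of Frobenius elements at the remaining places is dense. Let $G'$ and $T$ be as in Theorem \ref{rigid}.

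Let $\sigma\in T$ be a Frobenius element above $v$. The $\Pi$-conjugacy class of the pro-$\ell$ truncation of $s_n(\sigma)$ is determined by a rational point of the reduction of $X$ at $v$. There are finitely many such classes, and they are closed. Since $s_n$ converges to $s$, the cocycle $c_n$ is trivial at $\sigma$ for large $n$. As $T$ is finite, $c_n$ is a coboundary on $G'$ for large $n$.

Replace $K$ by the fixed field of $G'$. By Proposition \ref{link} the classes $\delta(s,s_n)$ lie in the finite torsion subgroup of $H^1(K,TJ)$ for large $n$. They converge to zero, so they are eventually zero. By \ref{delta} this means that $s_n$ is conjugate to $s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{descent}]
By Harari and Stix \cite{HS}, an adelic point survives every torsor under a finite group scheme if and only if its local sections are the localisations of a section of \eqref{seq}. This is a Selmer section, and it determines the point at all finite places. There are only finitely many choices at the infinite places.
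\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
By Theorem \ref{main} and \ref{delta} there is an $n_0$ such that $\delta(s_x,s)$ has non-zero image in $H^1(K,J[n_0])$ for every $s\in\Sel(X/K)$ other than $s_x$. If $s$ lifts to $X_n$ then the image of this class in $H^1(K,J[n])$ is zero. So when $n_0$ divides $n$, every Selmer section of $X_n$ lies above $s_x$. The lifts of $s_x$ are the sections attached to the rational points of the fibre above $x$.
\end{proof}

\end{document}
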